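# Hilbert polynomials and the shape of asymptotic Betti tables

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the $d$-th member of a sequence of increasingly positive embeddings of a projective variety, syzygies of weight $q$ first appear in a homological degree of order $d^{q-1}$. We prove, in characteristic zero and for $q\ge2$, that this degree differs by a bounded amount from the smallest Hilbert polynomial of a $(q-1)$-dimensional subscheme on which the given sheaf has nonzero top cohomology. On smooth varieties we locate the last nonzero syzygy of each weight with the same precision. An example shows that for coherent sheaves the bounded error need not be eventually constant.

## 1. Introduction

We show that the rows of the Betti table of a very positive embedding begin and end, up to a bounded error, at the values of certain Hilbert polynomials. All the nonconstant coefficients of these polynomials can therefore be read off from the shape of the table.

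Let $X$ be a projective variety over an algebraically closed field $\mathbb K$ of characteristic zero, and let $B$ be a coherent sheaf on $X$. Put $L_d=A^{\otimes d}\otimes L_0$, with $A$ ample and $L_0$ an arbitrary line bundle. The Koszul cohomology group $K_{p,q}(X,B;L_d)$ is the space of minimal $p$-th syzygies of degree $p+q$ of $\bigoplus_i H^0(B\otimes L_d^{\otimes i})$ over $\operatorname{Sym}H^0(L_d)$. We write $c_q(d)$ for the least $p$ for which it is nonzero. For a subscheme $Z\subset X$ we let $B_Z=B\otimes\mathcal O_Z$ and $P_Z(d)=\chi(L_d|_Z)$. Polynomials are ordered by their values at large $d$.

**Theorem 5.2.** *Let $q\geq2$, and suppose that $H^{q-1}(B_Z)\neq0$ for some subscheme $Z$ of dimension $q-1$. Among the Hilbert polynomials of all such subschemes there is a smallest one, $P_q$, and*
$$c_q(d)=P_q(d)+O(1).$$

The hypothesis holds whenever $\dim\operatorname{Supp}B\geq q$. For instance, when $B=\mathcal O_X$ and $L_d=A^{\otimes d}$, the third row detects both the degree and the sectional genus of the smallest surface $Z\subset X$ with $H^2(\mathcal O_Z)\ne0$. For the other end of a row we prove:

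**Theorem 5.3.** *Let $X$ be smooth of dimension $n$, let $B$ be a line bundle, and put $B^\dagger=\omega_X\otimes B^{-1}$. Let $1\le q\le n-1$, and assume that $q=1$ or $H^{q-1}(B)=0$. Let $P^\dagger_q$ be the smallest Hilbert polynomial of a subscheme $Z$ of dimension $n-q$ for which $H^{n-q}(B^\dagger)\to H^{n-q}(B^\dagger_Z)$ is not surjective. The largest $p$ with $K_{p,q}(X,B;L_d)\ne0$ is*
$$h^0(L_d)-P_q^\dagger(d)+O(1).$$

Ein and Lazarsfeld proved that $c_q(d)=O(d^{q-1})$ and conjectured that this order is correct [EL12]. Raicu reduced the conjecture to line bundles on products of projective spaces, leaving open what the best vanishing bound should be [Rai, Appendix]. Park then proved the conjecture [P1]. For line bundles on smooth varieties he also showed that the rows have no gaps, and found the order of growth of their distance from either edge of the table [P2]. Those ends of rows not covered by the two theorems above lie within a bounded distance of an edge. The shape of the table is thus determined up to a bounded number of entries.

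That subschemes produce syzygies is the idea behind the secant constructions of [EGHP, EL12]. Our contribution is the converse, which one may view as an analogue in higher weight of the gonality theorem [EL15] and of [ELY].

For Veronese varieties we obtain the value conjectured in [EL12] (see also [EEL]) up to a bounded error.

**Corollary 5.4.** *For fixed $b\ge0$ and $2\le q\le n$, the least $p$ with $K_{p,q}(\mathbb P^n,\mathcal O(b);\mathcal O(d))\neq0$ is $\binom{d+q}{q}-\binom{d-b-1}{q}+O(1)$.*

We do not determine the bounded term, and so we do not prove the exact form of that conjecture. In the generality of Theorem 5.2 there is no exact polynomial formula:

**Theorem 6.1.** *There is a coherent sheaf on a projective space for which, with $L_d=\mathcal O(d)$, the difference $c_2(d)-P_2(d)$ depends on the parity of $d$ for all large $d$.*

The proof of Theorem 5.2 lowers $d$ in steps. We filter a Koszul class by a general divisor, and a slope argument shows that its leading term is a Koszul class for a smaller value of $d$. The homological degree drops by an amount governed by a class of lower weight on the divisor. The main point is that this drop can be smaller than the Hilbert polynomial predicts only a bounded number of times.

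Section 2 collects the geometric preliminaries. Section 3 proves a vanishing theorem for products of kernel bundles of unrelated degrees. In Section 4 we construct the inductive step, and in Section 5 we iterate it. Section 6 contains the example. The Appendix supplies the first case of the induction.

## 2. Preliminaries

### 2.1. Classes and carriers

By treating congruence classes of $d$ separately, we may assume that $A=\mathcal O(1)$ embeds $X$ in $\mathbb P^N=\mathbb PH^0(A)$. We may also assume that $\mathbb K$ is uncountable.

A divisor of degree $a$ is a member of $|\mathcal O(a)|$. We call it *generic* if it is generic over a countable field of definition of all divisors and sheaves chosen before it. Generic divisors are dense. Any two choices are conjugate under an automorphism of $\mathbb K$, so constants attached to sheaves built from them do not depend on the choice. Given $C$, a dimension count shows that a generic divisor of large degree contains no positive-dimensional subvariety of degree at most $C$.

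Let $W_d=H^0(L_d)$, $M_d=\ker(W_d\otimes\mathcal O\to L_d)$ and $E^d_m=\bigwedge^mM_d$. We have exact sequences
$$0\to E^d_m\to\textstyle\bigwedge^mW_d\otimes\mathcal O\to Q^d_m\to0,\qquad Q_m^d=E^d_{m-1}\otimes L_d.\tag{2.1}$$
For $q\ge2$ and $d\gg0$ one has $K_{p,q}(X,B;L_d)=H^{q-1}(Q^d_{p+q}\otimes B)$ for all $p$ [P1, Prop. 2.1].

**Definition 2.1.** A *class of type $(r,m,d)$* for $B$ is a nonzero linear map $\phi:H^r(Q^d_m\otimes B)\to U$ to some vector space. We call $d$ its *level*. Its *shadow* is the induced map on $\bigwedge^mW_d\otimes H^r(B)$. Given a subspace $V\subset H^r(B)$, we say that $\phi$ *kills* $V$ if its shadow vanishes on $\bigwedge^mW_d\otimes V$. A *carrier* of $(B,V)$ is a subscheme $Z$ of dimension $r$ such that $V\to H^r(B_Z)$ is not surjective.

We write $\Delta_aP(d)=P(d)-P(d-a)$. If a divisor $D$ of degree $a$ contains no associated point of $B$, then $\partial:H^{r-1}(B_D(a))\to H^r(B)$ denotes the connecting map. For a sheaf of dimension $r$ it suffices that $D$ contain no $r$-dimensional component of the support, since subsheaves of smaller dimension do not affect $H^r$.

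### 2.2. The filtration defined by a divisor

Let $x\in H^0(\mathcal O(a))$ define $D$. For $\omega\in\bigwedge^iW_{d-a}$, let $x*\omega\in\bigwedge^iW_d$ be obtained by multiplying every factor by $x$. Put $\bar W=W_d/xW_{d-a}$, and let $\bar M$ and $\bar Q_j$ be the corresponding bundles on $D$. The vector bundle $\Sigma=M_d/xM_{d-a}$ is the kernel of $\bar W\otimes\mathcal O\to L_d|_D$. This gives exact sequences
$$\begin{gathered}0\to\textstyle\bigwedge^j\Sigma\to\bigwedge^j\bar W\otimes\mathcal O\to\bar Q_j\to0,\\ 0\to\textstyle\bigwedge^j\bar W\otimes\mathcal O(-a)\to\bigwedge^j\Sigma\to\bigwedge^j\bar M\to0.\end{gathered}\tag{2.2}$$

The subbundles $xW_{d-a}\otimes\mathcal O$ and $xM_{d-a}$ induce increasing filtrations $F_j$ of the three terms of (2.1) by locally free sheaves. Here $F_j$ allows at most $j$ factors outside the subbundle. With $E'=E^{d-a}_{m-j}$ and $Q'=Q^{d-a}_{m-j}$, we have $\operatorname{gr}_jE=E'\otimes\bigwedge^j\Sigma$ and
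$$0\to E'\otimes\bar Q_j\to\operatorname{gr}_jQ\to Q'\otimes\textstyle\bigwedge^j\bar W\to0.\tag{2.3}$$
As $x$ varies, these become sheaves on $X\times|\mathcal O(a)|$ that are flat over $X$. The graded pieces then acquire the twist $\mathcal O(j-m)$ from the second factor. We denote the projection to that factor by $\pi$.

### 2.3. Residues

If $\dim Z=r$, then $H^r(B_Z)^*=\operatorname{Hom}(B,\omega_Z)$. The *support* of an element $e$ of this space is the subscheme defined by its annihilator. A *residue* of dimension $r$ for $B$ is a pair $(Z,e)$ in which $e\neq0$ has support $Z$. Such a scheme $Z$ is pure. Every carrier of $(B,V)$ contains the support of a residue that kills $V$.

**Lemma 2.2.** *Suppose that $B(b)$ is globally generated, and let $(Z,e)$ be a residue of dimension $r$ and degree $\delta$. Then*
$$h^0(\mathcal O_Z(t))\le\delta\cdot h^0(\mathcal O_{\mathbb P^r}(t+b+\delta-r-2)).$$
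*For fixed $b$ and $\delta$, these schemes $Z$ form a bounded family.*

*Proof.* Choose a finite linear projection $f:Z\to\mathbb P^r$. The torsion-free sheaf $f_*\mathcal O_Z$ has rank $\delta$ and is generically generated by $\delta$ forms of degree $\delta-1$. Dually, $f_*\omega_Z\subset\mathcal O(\delta-r-2)^{\oplus\delta}$. The element $e$ embeds $\mathcal O_Z$ in a sum of copies of $\omega_Z(b)$. Projecting to $\delta$ suitable summands, we get $f_*\mathcal O_Z\subset\mathcal O(b+\delta-r-2)^{\oplus\delta}$. This proves the inequality and bounds the slope of $\mathcal O_Z$ from above.

The characteristic polynomials of the remaining coordinates cut out an $r$-dimensional complete intersection of type $(\delta,\dots,\delta)$ containing $Z$. By Grothendieck's lemma [HL, Lemma 1.7.9], the pure $r$-dimensional quotients of a bounded family of $r$-dimensional sheaves are bounded once their slopes are bounded above. ∎

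**Lemma 2.3.** *Fix $B$, $C$ and $r\ge1$. For a residue $(Z,e)$ of dimension $r$ and degree at most $C$, let $\Gamma\subset Z\cap D$ be the support of $e\circ\partial$. The residue may depend on the divisors below.*

(a) *If $D$ is generic of sufficiently large degree $a$, then $P_\Gamma-\Delta_aP_Z$ is constant.*

(b) *There is $\nu_0$ such that, in any sequence of generic divisors, all but at most $\nu_0$ meet $Z$ properly and satisfy $\Gamma=Z\cap D$.*

*Proof.* Let $\mathcal C$ be the cokernel of the embedding $\mathcal O_Z\to\omega_Z(b)^{\oplus}$ used above. If $D$ meets $Z$ properly, then $e\circ\partial$ is the reduction of $e$ followed by the adjunction inclusion $\omega_Z(a)|_D\subset\omega_{Z\cap D}$. The ideal of $\Gamma$ in $Z\cap D$ is therefore $\mathcal Tor_1(\mathcal C,\mathcal O_D)$.

The sheaves $\mathcal C$ form a bounded family, so their associated subvarieties have bounded degree. In (a), the divisor contains none of positive dimension, and the Tor sheaf has finite length. For (b), the pair $(Z,e)$ is defined over an extension, of bounded transcendence degree $\nu_0$, of a field of definition of $B$. All but $\nu_0$ of the divisors remain generic over this extension, and for these the Tor sheaf vanishes. ∎

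We will use a consequence of Macaulay's theorem: the Hilbert function of a scheme of dimension $s$ and degree $\delta$ is at least that of a hypersurface of degree $\delta$ in $\mathbb P^{s+1}$. Its use in finding subvarieties of low degree is in the spirit of [Otw].

**Lemma 2.4.** *Given $r\ge1$ and $C$, there is $C'$ such that the following holds for every $B$ and all $a\ge a_0(B,C)$. Suppose that $\Gamma\subset X$ imposes at most $Ca^r$ conditions on forms of degree $t=\lfloor a/(2N+2)\rfloor$. Let $Y\subset X$ be cut out by the forms of degree $t$ vanishing on $\Gamma$. Then $\dim Y\le r$, and the $r$-dimensional part of $Y$ has degree at most $C'$.*

*Moreover, let $D$ be a divisor of degree $a'\ge3a/4$ containing no associated point of $B$ and no $r$-dimensional component of $Y$. Then every functional on $H^{r-1}(B_{Y\cap D}(a'))$ that kills $\partial^{-1}V$ equals $e\circ\partial$ for some $e\in H^r(B_Y)^*$ that kills $V$.*

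*Proof.* The first assertion follows from Macaulay's bound. Tensor the Koszul complex on the equations of $Y$ with $B(a')$. Its homology sheaves have dimension at most $r$, and the sheaves $B(a'-it)$ have no higher cohomology for $i\le N+1$. Hence $H^r(I_YB(a'))=0$, so $H^{r-1}(B(a'))$ surjects onto $H^{r-1}(B_Y(a'))$.

The functional therefore kills the kernel of the map $\partial$ for $Y$, and so has the form $e\circ\partial$. Since $H^r(B(a'))=0$, we have $V=\partial(\partial^{-1}V)$, and $e$ kills $V$. ∎

**Corollary 2.5.** *Given $r\geq2$ and $C$, there is $C'$ with the following property. For every $B$ and generic $D$ of degree $a\gg0$, each residue for $B_D(a)$ of dimension $r-1$ and degree at most $Ca$ that kills $\partial^{-1}V$ has the form $e\circ\partial$. Here $(Z,e)$ is a residue for $B$ of dimension $r$ and degree at most $C'$ that kills $V$.*

*Proof.* The sheaf $B_D(a)$ is globally generated. Lemma 2.2 with $b=0$ verifies the hypothesis of Lemma 2.4, with a constant depending only on $C$ and $r$. ∎

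### 2.4. Two lemmas on tensors

**Lemma 2.6.** *Let $(\Gamma,e)$ be a residue of dimension $r\ge0$ and let $0\ne\omega\in\bigwedge^jW_d^*$. If $\omega\otimes e$ kills the image of $H^r(E_j^d\otimes B_\Gamma)$, then $W_d\to H^0(L_d|_\Gamma)$ has rank at most $j$.*

*Proof.* Use the Koszul map $\bigwedge^{j+1}W_d\otimes L_d^{-1}\to E^d_j$. Every contraction $s\in W_d$ of an element of $\bigwedge^{j+1}W_d$ with $\omega$ satisfies $se=0$, and hence vanishes on $\Gamma$. These sections span the orthogonal of $\{\lambda\in W_d^*:\lambda\wedge\omega=0\}$, and the latter space has dimension at most $j$. ∎

**Lemma 2.7.** *Let $0\ne\Psi\in G\otimes V_1\otimes\dots\otimes V_\nu$ with $\nu\geq2^{\dim G}k$. There are a vector $e\in G$ and $k$ indices $b$ such that, for each of them, some contraction of $\Psi$ with a functional on $\bigotimes_{c\ne b}V_c$ has the form $e\otimes\omega_b\ne0$.*

*Proof.* We use induction on $\dim G$, the case $\dim G=1$ being clear. Split the factors into two halves. Write $\Psi\in G\otimes V'\otimes V''$, with $V'$ and $V''$ minimal subspaces of the two tensor products, and say $\dim V'\ge\dim V''$.

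For some nonzero $\epsilon\in G^*$, the map $\epsilon(\Psi):V'^*\to V''$ has a kernel. This is clear if the dimensions differ, and otherwise we choose a zero of the determinant. Contracting with a kernel vector gives an element of $\ker\epsilon\otimes V''$, which is nonzero by the minimality of $V'$. Apply the induction hypothesis to it. ∎

## 3. Vanishing for products of kernel bundles

On the space of hyperplanes $H\subset\mathbb P^n$, let $\mathcal T$ be the bundle with fiber $H^0(\mathcal O_H(1))$. It is stable of slope $1/n$, so its Schur functors are semistable. For a representation $\mathcal F$ of $GL(\mathcal T)$ of degree $w$, it follows that
$$\operatorname{Hom}(\mathcal F,\mathcal O(h))\ne0\ \Longrightarrow\ w\le nh.\tag{3.1}$$

**Proposition 3.1.** *Given $n$, $s$ and $q\geq1$, there is a constant $c$ with the following property. Let $M_\delta$ be the kernel bundle of $\mathcal O_{\mathbb P^n}(\delta)$, and let $E=\bigotimes_{i=1}^s\bigwedge^{m_i}M_{\delta_i}$ with all $\delta_i\ge1$. Put $\rho=\max_i(1,m_i/\delta_i^{q-1})$. Then $H^{q'}(E(b))=0$ for $q'\geq q$ and $b\ge c\rho$.*

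For a single factor, a bound of this kind is due to Park [P1]. We will need the case of degrees $\delta_i$ of very different sizes.

*Proof.* We use induction on $n$, then descending induction on $q$, then induction on $s$. Only $q'=q$ needs proof. The bundle $\bigwedge^mM_\delta$ is $m$-regular, and regularity is subadditive in tensor products [Laz, §1.8]. This settles $q=1$. Let $q\geq2$ and $\delta_1\le\dots\le\delta_s$.

*Claim.* There are $c_0,\gamma>0$ with the following property. If $\delta_1\geq2$, $b\ge c_0\rho$ and $H^q(E(b))\neq0$, then $H^q(E'(b'))\ne0$ for some $b'\ge(1+\gamma)b$ and some $E'=\bigotimes\bigwedge^{m_i-j_i}M_{\delta_i-1}$.

Assume the Claim, and choose $\Delta$ with $(1-1/\Delta)^{1-q}\le1+\gamma$. As long as $\delta_1>\Delta$, the Claim lowers $\delta_1$ without decreasing $b/\rho$. Once $\delta_1\le\Delta$, we have $m_1\le\Delta^{q-1}\rho$. The first factor is then resolved by sums of the bundles $\mathcal O(-m_1-i)$, and induction on $s$ gives the vanishing when $b/\rho$ is large.

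To prove the Claim, filter each factor using a hyperplane $H=\{x=0\}$. For $J=(j_1,\dots,j_s)$, write $F_J$ and $\operatorname{gr}_J$ for the tensor products of the corresponding pieces.

*Step 1.* By (2.2), $\operatorname{gr}_J$ contains $E'(-s)\otimes\bigotimes\bigwedge^{j_i}\bar W_i$. Both the quotient and $\operatorname{gr}_J|_H$ are filtered by products of at most $2s$ exterior powers of kernel bundles on $H$, with twists at least $-s$. For $c_0$ large, the induction hypotheses give the following for all $k\geq0$:

- $\operatorname{gr}_J(b+k)$ has no cohomology above degree $q$;
- $H^q(\operatorname{gr}_J(b+k))$ is a quotient of $H^q(E'(b+k-s))\otimes\bigotimes\bigwedge^{j_i}\bar W_i$;
- $H^q(F_J(b))\to H^q(F_J(b+k))$ is surjective.

The same holds when only the first $i$ factors are filtered, with $i$ in place of $s$.

*Step 2.* Take $J$ lexicographically least such that $u:H^q(F_J(b))\to H^q(E(b))$ is nonzero. By homogeneity, $J$ does not depend on $H$. Filter only the first $i$ factors and let $H$ vary. Minimality and Step 1 give a nonzero map
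$$\bigotimes_{k\le i}\textstyle\bigwedge^{j_k}\operatorname{Sym}^{\delta_k}\mathcal T\longrightarrow\mathcal O\big(\sum_{k\le i}(m_k-j_k+1)\big).$$
By (3.1), $j_i\le2ns\rho\,\delta_i^{q-2}$.

*Step 3.* Split each space of sections as $\bar W_i\oplus xW_i'$. Let $\mathcal K$ be the tensor product of the Koszul resolutions
$$\textstyle\bigwedge^{m_i}W_i\otimes\mathcal O\to\bigwedge^{m_i-1}W_i\otimes\mathcal O(\delta_i)\to\cdots$$
of the factors of $E$. On the summand with $m_i-j_i'$ factors in $xW'_i$, allow a pole along $H$ of order $\max\big(0,\,k-\sum_i\max(0,j_i'-j_i)\big)$. The parts of the differential that raise some $j_i'$ are divisible by $x$, so this defines a complex $\mathcal K^+\supset\mathcal K$. The map $F_J\to\mathcal K^+$ factors through $F_J(kH)$.

Filter $\mathcal K^+/\mathcal K$ by the order of the pole. The graded pieces are sums of resolutions of positive twists of bundles $\bigotimes\bigwedge^{j_i'}\bar M_i$ with $j_i'\le j_i+k$. Let $\bar c$ be the constant for $(n-1,s,q-1)$, and take $k=\lfloor b/2\bar c\rfloor$. If $c_0\ge4ns\bar c$, Step 2 gives $\mathbb H^{q-1}((\mathcal K^+/\mathcal K)(b))=0$. Thus $H^q(E(b))$ injects into $\mathbb H^q(\mathcal K^+(b))$.

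Suppose that $H^q(\operatorname{gr}_J(b+k))=0$. By Step 1, the group $H^q(F_J(b+k))$ is then spanned by the images of the groups $H^q(F_{J'}(b))$, where $J'$ is obtained by lowering one entry of $J$. These map to zero in $H^q(E(b))$, which forces $u=0$, a contradiction. Hence $H^q(E'(b+k-s))\neq0$, and the Claim holds with $\gamma=1/4\bar c$. ∎

We return to $X$. Having fixed $C$, we say that $E^d_m$ has *order* $k$ if $m\le Cd^k$.

**Corollary 3.2.** *Fix $B$, $C$, $s$ and $q\ge1$. Let $\mathcal F=B\otimes\mathcal N\otimes\bigotimes_{i=1}^sE^{d_i}_{m_i}$, where $\mathcal N$ is $\mathcal O(b)$ or $L_b$. The following hold once $b$ and all the $d_i$ are large.*

(a) *If all factors have order $q-1$, then $H^i(\mathcal F)=0$ for $i\ge q$. This is uniform for $B$ in a bounded family.*

(b) *Fix $a$ as well, and let $\mathcal D\subset X\times|\mathcal O(a)|$ be the universal divisor. If all factors have order $q-1$, then $R^i\pi_*(\mathcal F|_{\mathcal D})=0$ for $i\geq q$.*

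(c) *Put $d=\max d_i$. Suppose that each factor either has order $q-1$, or has order $q$ and $d_i\ge d/2$. Then there is no nonzero map $R^q\pi_*(\mathcal F|_{\mathcal D})\to\mathcal O(h)$ with $h\le Cd^q$.*

*Proof.* Embed $X$ in $\mathbb P^n$ by $\mathcal O(a)$, taking $a=1$ for (a). Write $L_d=L'\otimes\mathcal O_{\mathbb P^n}(\delta)$, with $L'$ drawn from a finite list of globally generated line bundles and with $H^0(L')\otimes H^0(\mathcal O_{\mathbb P^n}(\delta))\to W_d$ surjective. Up to a trivial summand, $M_d$ is an extension of $M_{L'}\otimes\mathcal O_{\mathbb P^n}(\delta)$ by $H^0(L')\otimes M_\delta$.

Thus $\mathcal F$ is a summand of a sheaf filtered by products $E\otimes B_1\otimes\mathcal O_{\mathbb P^n}(b_1)$. Here $E$ is as in Proposition 3.1, $B_1$ comes from a finite list, and $b_1$ is large. Resolving $B_1$ by line bundles proves (a). Resolving $\mathcal O_{\mathcal D}$ then proves (b).

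In (c), the direct images above degree $q$ vanish, so $R^q\pi_*$ is right exact on the sheaves involved. We may therefore assume that $\mathcal F=E(b_1)$ on $\mathbb P^n$. Its restriction to $\mathcal D$ is filtered by sums of the sheaves $\bigotimes\bigwedge^{j_i}\bar M_i(b_1)$, twisted by $\pi^*\mathcal O(\sum(j_i-m_i))$. If $R^q\pi_*$ of one of these maps nontrivially to $\mathcal O(h)$, then (3.1) gives $\sum j_i\delta_i=O(d^q)$. Hence $j_i=O(\delta_i^{q-1})$ for every $i$. But then this direct image vanishes, by Proposition 3.1 on the hyperplane. ∎

Locally over $|\mathcal O(a)|$, the quotient $\bar Q_j$ of $Q^d_j|_{\mathcal D}$ is a direct summand. Parts (b) and (c) therefore apply with a factor $\bar Q_j$, which supplies the twist $\mathcal N=L_d$.

**Lemma 3.3.** *Fix $t\ge1$ and let $d\gg0$. Let $\Psi_x$ be a nonzero family of linear maps on $\bigwedge^mW_d$, homogeneous of degree $h$ in the linear form $x$. For general $x$, the map $\Psi_x$ is nonzero on some $\omega_1\wedge(x*\omega_2)\wedge(x^t*\omega_3)$ in which $\omega_1$ has at most $2N(m+h)/d$ factors and $\omega_2$ has at most $2N(tm+h)/d$ factors.*

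*Proof.* Choose the numbers of factors $(j_1,j_2)$ lexicographically least. As $x$ varies we obtain nonzero maps
$$\textstyle\bigwedge^{j_1}\bar W\to\mathcal O(m+h),\qquad\bigwedge^{j_1}\bar W\otimes\bigwedge^{j_2}(xW_{d-1}/x^tW_{d-t})\to\mathcal O(tm+h).$$
For $i<t$, the bundle $x^iW_{d-i}/x^{i+1}W_{d-i-1}$ is a quotient of a sum of copies of $(\operatorname{Sym}^{\delta-i}\mathcal T)(-i)$, where $\delta=d-O(1)$. These have slope at least $d/2N$, and (3.1) applies. ∎

## 4. Inductive approach to Koszul classes

Fix $r\geq1$. For a generic divisor $D$ of degree $a$, let
$$\Lambda^l_j=\ker\big(\textstyle\bigwedge^jW_l\otimes\mathcal O(a)\to Q^l_j(a)|_D\big).$$
It fits in exact sequences
$$\begin{gathered}0\to\textstyle\bigwedge^jW_l\otimes\mathcal O\to\Lambda^l_j\to E^l_j(a)|_D\to0,\\ 0\to E^l_j(a)\to\Lambda^l_j\to Q^l_j\to0.\end{gathered}\tag{4.1}$$

Let $\psi$ be a class of type $(r,m,d)$ for $B\otimes\Lambda^l_j$. The first sequence defines its *restriction* to $B$, with values in $\operatorname{Hom}(\bigwedge^jW_l,U)$. Composing the shadow of $\psi$ with the connecting map to $H^r(B\otimes\Lambda^l_j)$ gives its *layer*
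$$\eta:H^{r-1}(Q^l_j\otimes B_D(a))\longrightarrow\operatorname{Hom}(\textstyle\bigwedge^mW_d,U).$$
By naturality, the shadow of the layer is the shadow of the restriction composed with $\partial$.

**Proposition 4.1.** *Fix $B$, $C$, $a$, and let $\phi$ be a class of type $(r,m,d)$ with $m\le Cd^r$ and $d\gg0$. Let $j$ be least such that $\phi$ is nonzero on $H^r(F_jQ\otimes B)$ for some divisor $D$ of degree $a$. Then $j=O(d^{r-1})$. For general $D$, the class $\phi$ induces a nonzero map*
$$\phi':H^r(Q^{d-a}_{m-j}\otimes B)\otimes\textstyle\bigwedge^j\bar W\to U.$$
*This map is the restriction of a class $\tilde\phi$ for $B\otimes\Lambda^d_j$. The layer of $\tilde\phi$ is given by $\phi(\partial((x*\omega)\wedge\xi))$, for $\omega\in\bigwedge^{m-j}W_{d-a}$ and $\xi\in H^{r-1}(\bar Q_j\otimes B_D(a))$, where a splitting $\bar W\subset W_d$ has been chosen.*

*Proof.* Work over $|\mathcal O(a)|$. By Corollary 3.2(a,b), the terms of (2.3) tensored with $B$ have no direct images above degree $r$. So $R^r\pi_*$ is right exact along the filtration, and it commutes with base change for the locally free terms.

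Let $R$ be the kernel of $F_jQ\to Q'\otimes\bigwedge^j\bar W$. It is a vector bundle, and an extension of $E'\otimes\bar Q_j$ by $F_{j-1}Q$. By the minimality of $j$, the restriction of $\phi$ to $R$ comes from a map
$$R^r\pi_*(E'\otimes\bar Q_j\otimes B)\to U\otimes\mathcal O(m-j).$$
This map vanishes by Corollary 3.2(c). Hence, for each $D$, the class $\phi$ kills $H^r(R\otimes B)$, and $H^{r+1}(R\otimes B)=0$. This defines $\phi'$. Letting $D$ vary, we get a nonzero map $\bigwedge^j\bar W\to\mathcal O(m-j)$, so $j=O(m/d)$ by (3.1).

Now fix $D$. For a local section $\sigma$ of $\bigwedge^j\Sigma(a)$, the section $(x*\omega)\wedge\sigma$ of $Q(a)$ vanishes along $D$. Dividing it by $x$ gives a map
$$\textstyle\bigwedge^{m-j}W_{d-a}\otimes\bigwedge^j\Sigma(a)\to Q.$$
Let $F^+\subset Q$ be the sum of its image and $F_jQ$. If $\omega$ is a local section of $E'$, then $(x*\omega)\wedge\sigma$ already vanishes in $F_jQ(a)|_D$, and its quotient by $x$ lies in $R$. It follows that $F^+/R=Q'\otimes\bigwedge^j\Sigma(a)$.

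So $\phi$ descends to $H^r$ of this quotient tensored with $B$. Pulling back along $\Lambda_j^d\to\bigwedge^j\Sigma(a)$ gives $\tilde\phi$. The formula for the layer follows from the naturality of connecting maps. ∎

**Definition 4.2.** A *step of length $a$* replaces $\phi$ by a class of type $(r,m-j,d-a)$, as follows. Choose a generic $D$ and a linear map $T\to\bigwedge^j\bar W$ such that the map to $\operatorname{Hom}(T,U)$ induced by $\phi'$ is nonzero, and take this map. We call $j$ the *cost* of the step. Unless otherwise specified, $T=\bigwedge^j\bar W$.

The new shadow is a restriction of the old one, so a step preserves the property of killing $V$.

**Lemma 4.3.** *Fix $B$, $C$, $k$, and let $a$, $d$, $l$ be large. If $m\le Cd^r$ and $j\le Cl^r$, then*
$$H^i(E^d_m\otimes B\otimes\Lambda^l_j(-k'))=0\quad\text{for }i>r\text{ and }0\le k'\le k.$$
*In particular, every class of type $(r,m,d)$ for $B\otimes\Lambda^l_j$ has nonzero shadow and nonzero layer.*

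*Proof.* Apply Corollary 3.2(a) to the second sequence in (4.1). The last assertion follows from (2.1) and from $H^r(B(a))=0$. ∎

The next result lets us shrink a layer to bounded size while keeping the class that lies over it.

**Proposition 4.4.** *Let $r\ge2$, take $a$ as in Lemma 4.3, and fix $a'$ and $C_1$. Let $\psi$ be a class of type $(r,m,d)$ for $B\otimes\Lambda^l_J$, where $m\le Cd^r$, $J\le C_1l^{r-1}$ and $0\ll l\le2d$. Suppose that a step of length $a'$ and cost $j$ takes its layer $\eta$ to $\eta_1$.*

*Then $\eta_1$ is the layer of a class $\psi_1$ of type $(r,m,d)$ for $B\otimes\Lambda^{l-a'}_{J-j}$. The restriction of $\psi_1$ to $B$ is obtained from that of $\psi$ by a linear map $\bigwedge^{J-j}W_{l-a'}\otimes T\to\bigwedge^JW_l$.*

*Proof.* Filter $\bigwedge^JW_l$ and $Q^l_J$ by the universal divisor of degree $a'$. Let $F_i\Lambda$ be the kernel of $F_i\bigwedge^JW_l\otimes\mathcal O(a)\to F_iQ^l_J(a)|_D$. Put $\Lambda'=\Lambda^{l-a'}_{J-i}$. By (2.3) and flatness over $X$, we have an exact sequence
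$$0\to B\otimes\operatorname{gr}_i\Lambda\to B\otimes\Lambda'\otimes\textstyle\bigwedge^i\bar W\to\mathcal P\to0,\qquad\mathcal P=E^{l-a'}_{J-i}\otimes\bar Q_i\otimes B_D(a).$$

Write $E=E^d_m$ and $Q=Q^d_m$. By Corollary 3.2(b), $\mathcal P$ has no direct images above degree $r-1$, and $E\otimes\mathcal P$ has none above degree $r$. By Corollary 3.2(c), neither $R^{r-1}\pi_*\mathcal P$ nor $R^r\pi_*(E\otimes\mathcal P)$ maps nontrivially to $\mathcal O(J-i)$. It follows from (2.1) that $Q\otimes\mathcal P$ has no direct images above degree $r-1$, and that $R^{r-1}\pi_*(Q\otimes\mathcal P)$ has no nonzero map to $\mathcal O(J-i)$. By Lemma 4.3, $Q\otimes B\otimes\Lambda'$ has no cohomology above degree $r$.

Let $i$ be least such that $\psi$ is nonzero on $H^r(Q\otimes B\otimes F_i\Lambda)$ for some divisor. As in Proposition 4.1, the preceding facts show that $\psi$ factors through the surjection from this group onto $H^r(Q\otimes B\otimes\Lambda')\otimes\bigwedge^i\bar W$. For a general divisor the resulting class has nonzero layer, by Lemma 4.3. This layer is induced by $\eta$ on $F_i$, so $i\ge j$. Conversely $i\le j$, because $\eta$ is nonzero on $F_j$. Taking the divisor and the space $T$ of the given step yields $\psi_1$. ∎

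## 5. The first and last syzygies in a row

**Theorem 5.1.** *Fix $B$, an integer $r\ge1$, and a polynomial $P$ of degree $r$ with positive leading coefficient. There are constants $s$, $a_0$, $d_0$ with the following property. Let $V\subset H^r(B)$ be such that, for every carrier $Z$ of $(B,V)$, the difference $P_Z-P$ is bounded below as $d\to\infty$. Let $\phi$ be a class of type $(r,m,d)$ that kills $V$, with $d\geq d_0$ and $m\le P(d)$.*

*Then there is a sequence of steps of length at most $a_0$, starting from $\phi$ and stopping at the first level $\le d_0$, whose types $(r,m',d')$ satisfy*
$$m'-P(d')\le m-P(d)+s.$$
*In particular $m\geq P(d)-O(1)$, uniformly in $V$.*

The last assertion follows because $m'\ge0$ at the final level, and that level is bounded.

**Theorem 5.2.** *With the notation and hypothesis of the Introduction, $c_q(d)=P_q(d)+O(1)$. More generally, suppose that $r\geq1$ and that $(B,V)$ has a carrier. Then the Hilbert polynomials of its carriers have a least element $P$, and the least $m$ for which some class of type $(r,m,d)$ kills $V$ is $P(d)+O(1)$.*

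*Proof.* Every carrier contains one that supports a residue. By Lemma 2.2, those of bounded degree have finitely many Hilbert polynomials, so $P$ exists. Theorem 5.1 gives the lower bound.

For the upper bound, let $Z$ be a carrier with $P_Z=P$, and let $m=P(d)$ with $d\gg0$. The surjection $\bigwedge^mW_d\to\det H^0(L_d|_Z)$ induces a surjection $Q^d_m\to\mathcal O_Z$. Both maps
$$H^r(Q^d_m\otimes B)\to H^r(Q^d_m\otimes B_Z)\to H^r(B_Z)$$
are onto, the first by Corollary 3.2(a) and the second because $\dim Z=r$. Composing with a nonzero functional that kills $V$ gives the required class. For the first assertion, take $r=q-1$ and $V=0$. ∎

**Theorem 5.3.** *With the notation and hypotheses of the Introduction, the largest $p$ with $K_{p,q}(X,B;L_d)\neq0$ is $h^0(L_d)-P_q^\dagger(d)+O(1)$.*

*Proof.* Under the hypotheses, $K_{p,q}$ is the cokernel of $\bigwedge^{p+q}W_d\otimes H^{q-1}(B)\to H^{q-1}(Q^d_{p+q}\otimes B)$. Put $m=h^0(L_d)-p-q$, so that $(Q^d_{p+q})^*\cong E^d_m$. By Serre duality and (2.1), $K_{p,q}^*$ is the cokernel of
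$$\textstyle\bigwedge^mW_d\otimes H^{n-q}(B^\dagger)\to H^{n-q}(Q^d_m\otimes B^\dagger).$$
Apply Theorem 5.2 with $r=n-q$ and $V=H^{r}(B^\dagger)$. Complete intersections of large degree are carriers. ∎

**Corollary 5.4.** *For $B=\mathcal O(b)$ and $L_d=\mathcal O(d)$ on $\mathbb P^n$, with $b\geq0$ and $2\le q\le n$, we have $c_q(d)=\binom{d+q}q-\binom{d-b-1}q+O(1)$.*

*Proof.* By Lemma 2.2 with $t=0$, every carrier has degree at least $b+q+1$. A hypersurface of that degree in $\mathbb P^q$ is a carrier, and its Hilbert polynomial is the least one by Macaulay's bound. ∎

*Proof of Theorem 5.1.* We use induction on $r$, and then on $\dim\operatorname{Supp}B$. Choose $C$ with $P(d)\le(C-1)d^r$ for large $d$. Call a step of length $a$ at level $d$ *deficient* if its cost is less than $\Delta_aP(d)$. Only deficient steps increase $m-P(d)$. It suffices to bound their number and the amount by which each falls short. For $d_0$ large, the inequality $m\le Cd^r$ then persists throughout.

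If $r=1$, let $C'$ be given by Proposition A.1. If $r\geq2$, let $C'\geq r!(C+1)$ be given by Corollary 2.5 for the constant $r!(C+1)$. All divisors used to form the sheaves $\Lambda$ will have degree so large that they contain no $r$-dimensional subvariety of degree at most $C'$. Let $B'$ be the tensor product of $B$ with some such sheaves $\Lambda$. Then:

(i) *Every step on a class for $B'$ restricts to a step of the same cost for $B$.* Indeed, the cokernel of $B^{\oplus}\to B'$ has no carrier of degree at most $C'$. So it has no class with $m\le Cd^r$ for $d\gg0$. This follows from Proposition A.1 if $r=1$, and by induction on the support if $r\ge2$. Hence every such class for $B'$ has nonzero restriction, including the one produced by the step.

(ii) *A residue for $B'$ of degree at most $C'$ restricts to a residue for $B^\oplus$ with the same support.* The two sheaves agree at the generic points of the support. By Lemma 2.2, these supports lie in a bounded family independent of $B'$. The same applies to any fixed twist of $B'$.

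**The case $r=1$.** Fix a large $a$ and then a large $l$, and make steps of length $a$. A deficient step has cost $j<\Delta_aP$, which is a constant. At such a step, use the class $\tilde\phi$ of Proposition 4.1 and pull it back along the map $\Lambda^l_j\to\Lambda^d_j$ given by a form $g$ of degree $d-l$. By Lemma 3.3 with $h=0$ and $t=1$, the spaces $g*\bigwedge^jW_l$ span $\bigwedge^jW_d$. So we can choose $g$ to keep the restriction nonzero. Continue with this class. By (i), the procedure induces steps for $B$.

After $\nu$ deficient steps we have a class for $B\otimes\Lambda^l_{j_1}\otimes\dots\otimes\Lambda^l_{j_\nu}$, formed with generic divisors $D_1,\dots,D_\nu$, that kills the image of $V$. Proposition A.1 gives a residue for this sheaf that kills the same subspace, supported on a curve $Y$ of degree at most $C'$. By (ii), it restricts to a nonzero tensor
$$\Psi\in H^1(B_Y)^*\otimes\bigotimes_b\textstyle\bigwedge^{j_b}W_l^*,$$
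and $h^1(B_Y)$ is bounded independently of $\nu$. By (4.1), for each $b$ the tensor $\Psi$ kills the image of $H^0(E^l_{j_b}\otimes B_{Y\cap D_b}(a))$ under $\partial$.

If $\nu$ is large, Lemma 2.7 yields contractions $e\otimes\omega_b$, with one and the same $e$, for more than $\nu_0$ indices $b$. The support $Z$ of $e$ is a carrier of $(B,V)$. By Lemma 2.3(b), the pair $(Z\cap D_b,e\circ\partial)$ is a residue for one of these indices. Lemma 2.6 gives $j_b\ge a\deg Z\geq\Delta_aP$, a contradiction. So $\nu$ is bounded.

**The case $r\geq2$.** We record two consequences of the induction on $r$. Let $\mathcal F$ be any coherent sheaf and $D$ a generic divisor of sufficiently large degree $a$. Let $V_1\subset H^r(\mathcal F)$, and let $\eta$ be a class of type $(r-1,j,d)$ for $\mathcal F_D(a)$ that kills $\partial^{-1}V_1$. Assume that $j\le\Delta_aP(d)$ and $d\gg0$.

(iii) *There is a residue for $\mathcal F$ of degree at most $C'$ that kills $V_1$.* Otherwise, by Corollary 2.5, all carriers of $(\mathcal F_D(a),\partial^{-1}V_1)$ have degree greater than $r!(C+1)a$. The theorem for $r-1$ and the polynomial $rCa\,d^{r-1}$ then excludes $\eta$.

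(iv) *If $P_Z-P$ is bounded below for all residues as in (iii), then the theorem applies to $\eta$ with the polynomial $\Delta_aP$.* Its hypothesis holds by Corollary 2.5 and Lemma 2.3(a).

The bounds in both statements are uniform in $V_1$.

*Choice of the first divisor.* Choose $k_1$ such that the schemes in (ii) are cut out by forms of degree $k_1$. Then choose $k_2\geq k_1$ with the same property for the twist by $-k_1$. Take $a$ so large that (iii) and (iv) hold for $B$, and that Lemma 4.3 holds with $k=k_1+Nk_2$.

*Reduction to a fixed sheaf.* Make steps of length $a$ until a deficient one occurs, and form $\tilde\phi$ there. Its layer is nonzero by Lemma 4.3 and kills $\partial^{-1}V$. By (iv), the step falls short by a bounded amount. Moreover, the layer admits a sequence of steps whose types $(r-1,J,l)$ satisfy $J\le\Delta_aP(l)+O(1)$. Follow these steps for as long as $l$ is large enough for Proposition 4.4 to apply.

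We obtain a class $\psi$ for $B'=B\otimes\Lambda^l_J$, with $l$ and $J$ bounded. Up to conjugation there are finitely many possible sheaves $B'$. The restriction of $\psi$ is nonzero by the proof of (i), so it is the outcome of the deficient step for a suitable choice of $T$. The class $\psi$ kills the image $V'\subset H^r(B')$ of $\bigwedge^JW_l\otimes V$.

Lemma 4.3 with $m=0$, applied to the Koszul complex on the equations of $Z$ as in the proof of Lemma 2.4, gives:

(v) *If $Z$ supports a residue of degree at most $C'$ for $B'(-k')$, with $k'\in\{0,k_1\}$, then $H^r(B'(-k'))\to H^r(B'_Z(-k'))$ is surjective.*

*The remaining steps.* Choose $a'$ large in terms of $B'$, and make steps of length $a'$ on $\psi$. By (i) they induce steps for $B$. By Lemma 4.3, all the classes obtained have nonzero shadow. Since $\partial$ is an isomorphism for divisors of degree $a'$, each step has a nonzero layer. By (ii) and (iv), each deficient step falls short by a bounded amount. It remains to bound their number.

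Suppose that $\nu$ deficient steps have occurred, at levels $d_b$, with divisors $D_b$ and costs $j_b$. Contracting the other factors of the current shadow gives a nonzero tensor
$$\Psi\in H^r(B')^*\otimes\bigotimes_{b=1}^\nu\textstyle\bigwedge^{j_b}W_{d_b}^*.$$
Later steps act on a shadow only by linear operations on its last exterior power. Hence any contraction of $\Psi$ in the factors other than the $b$-th, composed with $\partial$, is the shadow of a scalar-valued component of the $b$-th layer.

If $\nu$ is large, Lemma 2.7 therefore provides $0\neq\epsilon\in H^r(B')^*$ and, for more than $\nu_0$ indices $b$, classes $\eta_b$ of type $(r-1,j_b,d_b)$ for $B'_{D_b}(a')$ with shadow $\omega_b\otimes(\epsilon\circ\partial)\neq0$.

By (iii) with $V_1=\ker\epsilon$, there is a residue $(Z,e)$ for $B'$ of degree at most $C'$ that kills $\ker\epsilon$. By (v), we can scale $e$ so that it induces $\epsilon$. As $\epsilon$ kills $V'$, the scheme $Z$ is a carrier of $(B,V)$ by (ii). Using Lemma 2.3(b), choose one of our indices $b$ for which $e\circ\partial$ has support $\Gamma=Z\cap D_b$.

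Let $f$ be a form of degree $k_1$ vanishing on $Z$. Then $f\eta_b$ has zero shadow. If $f\eta_b$ were nonzero, (iii) would give a residue for $B'(-k_1)$ killing all of $H^r(B'(-k_1))$, contrary to (v). So $f\eta_b=0$.

By Corollary 3.2(a), the functor $H^{r-1}(Q^{d_b}_{j_b}\otimes-)$ is right exact on the bounded family of sheaves involved. Hence $\eta_b$ comes from a class for $B'_\Gamma(a')$. For $a'$ large, $\partial$ is injective on $H^{r-1}(B'_\Gamma(a'))$, and by (v) this group is then a quotient of $H^{r-1}(B'_{D_b}(a'))$. The shadow of the class on $\Gamma$ must therefore be $\omega_b\otimes(e\circ\partial)$.

Every shadow kills the image of the left term of (2.1), so Lemma 2.6 applies and gives
$$j_b\ge P_\Gamma(d_b)=\Delta_{a'}P_Z(d_b)\ge\Delta_{a'}P(d_b).$$
These inequalities hold uniformly for large $d_b$, since $Z$ lies in a bounded family and $P_Z-P$ is constant or eventually increasing. This contradicts the deficiency of the $b$-th step. ∎

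## 6. An example: a periodic error term

**Theorem 6.1.** *There is a coherent sheaf $B$ on some $\mathbb P^N$ such that, for $L_d=\mathcal O(d)$ and $d\gg0$, the difference $c_2(d)-P_2(d)$ depends on the parity of $d$.*

As in [CS], the periodicity comes from a torsion line bundle on an elliptic curve.

*Proof.* Let $Y_0$ be an elliptic curve with distinct points $p,p'$, and let $\tau$ be a line bundle of order two on it. Put $\theta=\tau(p+p')$ and $G=H^0(\theta)$, so that $G\cong\theta|_p\oplus\theta|_{p'}$. Let $Y_1$ be the square-zero extension of $\mathbb P^1$ with structure sheaf $\mathcal O\oplus G\otimes\mathcal O(-3)$. It carries the module
$$\mathcal G_1=G\otimes\mathcal O\ \oplus\ \textstyle\bigwedge^2G\otimes\mathcal O(-3).$$
Form $Y$ by gluing $p$ and $p'$ to two points of $Y_1$. Let $\mathcal G\subset\theta\oplus\mathcal G_1$ consist of the pairs with equal images in $\theta|_p$ and in $\theta|_{p'}$. Then $\mathcal G$ is pure and $H^0(\mathcal G)=G$.

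Embed $Y$ in $\mathbb P^N$ by a line bundle restricting to $(\theta\otimes\tau)^{\alpha}$ on $Y_0$ and to the pull-back of $\mathcal O(\alpha)$ on $Y_1$, with $\alpha$ large and odd. Let $B=\mathcal Ext^{N-1}(\mathcal G,\omega_{\mathbb P^N})$. Put $W=H^0(\mathcal O_Y(d))$, with kernel bundle $M$. Forms vanishing on $Y$ only add a trivial summand to $M$, and do not change the first nonzero Koszul group. By duality, $c_2(d)=\dim W-2-k$, where $k$ is the largest integer with $H^0(\bigwedge^kM\otimes\mathcal G)\neq0$.

Such a section is a Koszul cycle in $\bigwedge^kW\otimes G$. Restricting to the reduced line shows that it only involves sections vanishing on that line. These form the space
$$(R\otimes G)\oplus S,\qquad R=H^0(\mathcal O_{\mathbb P^1}(\alpha d-3)),\quad S=H^0(L_d|_{Y_0}(-p-p')).$$
We may assume that the cycle has $k_1$ factors in $R\otimes G$ and $k_2$ factors in $S$.

The cycle condition on $Y_1$ says that the tensor is symmetric in all copies of $G$. So it lies in $\bigwedge^{k_1}R\otimes\operatorname{Sym}^{k_1+1}G\otimes\bigwedge^{k_2}S$. Thus $k_1\le\alpha d-2$, and equality occurs with $k_2=0$. The condition on $Y_0$ forces $k_2<\dim G=2$, by Green's vanishing theorem [Gr, I, Thm. 3.a.1].

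The kernel of $\operatorname{Sym}^{k_1+1}G\otimes\mathcal O\to\operatorname{Sym}^{k_1}G\otimes\theta$ is $\theta^{-k_1-1}$. The cycles with $k_1=\alpha d-2$ and $k_2=1$ are therefore the sections of
$$L_d|_{Y_0}(-p-p')\otimes\theta^{1-\alpha d}\cong\tau^{d+1}.$$
Hence $c_2(d)=\dim W-\alpha d$ for even $d$, and $c_2(d)=\dim W-\alpha d-1$ for odd $d$. ∎

## Appendix: curves carrying a class

We prove here the statement used in Section 5 for $r=1$. The passage to a Cartesian power follows [Gr, II] and [ELY].

**Proposition A.1.** *For every $C$ there is $C'$ such that the following holds for every $B$ and all $d\geq d_0(B,C)$. If a class of type $(1,m,d)$ with $m\le Cd$ kills $V$, then $(B,V)$ has a carrier of degree at most $C'$.*

*Proof.* Put $j=\lceil4NC\rceil$, and let $C'$ be given by Lemma 2.4 for $r=1$ and the constant $2j^N$. Take a generic divisor $D_0=\{x_0=0\}$ of large degree $a_1$, containing no curve of degree at most $C'$. By Proposition 4.1 and Lemma 4.3, there are a bounded $J$ and a section $\xi\in H^0(\bar Q_J\otimes B_{D_0}(a_1))$ such that
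$$\Psi(\omega)=\phi(\partial((x_0*\omega)\wedge\xi))$$
is a nonzero linear map on $\bigwedge^{m-J}W_{d-a_1}$. Choose $k$, then $t$, then $d$ sufficiently large.

*Separating the factors.* We claim that there are generic hyperplanes $H_b=\{x_b=0\}$, for $1\le b\le k$, such that $\Psi$ is nonzero on a wedge of sections of the following form. For each $b$ there is a group of at most $j$ sections divisible by $\ell_b^t$, where $\ell_b=x_1\cdots x_k/x_b$. All the other sections are divisible by $x_1\cdots x_k$.

We choose the $x_b$ in turn. At stage $b$, a bounded number of factors has been set aside. Apply Lemma 3.3 to each wedge set aside. Its bounds are less than $1$, so all these factors can be taken divisible by $x_b^t$. This gives a nonzero family of maps on the remaining factors, of bounded degree in $x_b$. Apply Lemma 3.3 to that family. Set aside $\omega_1$, which is the $b$-th group, together with $x_b*\omega_2$, and continue with $\omega_3$. This proves the claim.

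*Locating the factors.* Let $D=D_0+H_1+\dots+H_k$, of degree $a=a_1+k$. From now on bars refer to $D$. Choose a splitting $\bar W\subset W_d$ extending the one for $D_0$. After expanding, we may assume that the sections in the groups lie in $\bar W$ and that all others, apart from those of $\xi$, vanish on $D$. Let $\nu$ be $J$ plus the total size of the groups.

On $D\times D^\nu$, let $I$ be the product of the ideals of the diagonals $z_0=z_i$. These ideals and their quotients are flat over the first factor, so $I$ is also their tensor product. Let $\mathcal E$ be the direct image on $D^\nu$ of $B_D(a)\otimes\mathcal O/I$. Its fiber at $z$ is $H^0(B_\Gamma(a))$, where $\Gamma\subset D$ is defined by $\prod_i\mathfrak m_{z_i}$. By the Künneth formula,
$$H^0(\mathcal E\otimes L_d^{\boxtimes\nu})=H^0\big((\bar W^{\otimes\nu}/\bar M^{\otimes\nu})\otimes B_D(a)\big).$$
Wedging with the sections that vanish on $D$ and applying $\phi\circ\partial$ defines a linear map $\Theta$ on this space. It kills $\bar W^{\otimes\nu}\otimes\partial^{-1}V$.

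Let $b(i)$ be the group of the $i$-th factor, and put $f=\prod\ell_{b(i)}(z_i)$, where $i$ runs over the factors in the groups. By the claim, $\Theta$ is nonzero on a section $f^{t-1}\sigma$. Here $\sigma$ is divisible by each $x_0(z_i)\ell_{b(i)}(z_i)$, and hence is annihilated by each $x_{b(i)}(z_i)$.

Let $\mathcal S$ be the cokernel of $\partial^{-1}V\otimes\mathcal O\to\mathcal E$, and let $\Omega$ be the locus where $f\neq0$ and $z_i\in H_{b(i)}$ for all such $i$. If the support of $\mathcal S$ missed $\Omega$, then $f^{t-1}\sigma$ would vanish in $\mathcal S$, and $\Theta$ would kill it by Serre vanishing. The required bounds on $t$ and $d$ are uniform, since the subspaces $V$ form a bounded family. So the support of $\mathcal S$ contains a point of $\Omega$.

This point gives a finite scheme $\Gamma$ and a nonzero functional $\eta$ on $H^0(B_\Gamma(a))$ that kills $\partial^{-1}V$. The points in the $b$-th group lie on $H_b$ and on no other $H_c$. Thus $\Gamma$ has length at most $kj^N+O(1)\le2j^Na$.

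*Finding the curve.* Lemma 2.4 places $\Gamma$ in a scheme $Y$ of dimension at most one, whose one-dimensional part has degree at most $C'$. No curve of $Y$ lies in $D_0$, and at most $NC'$ of the $H_b$ contain one. Let $D''$ be the sum of these hyperplanes, and let $D'=D-D''$ have degree $a'$. Consider the exact sequence
$$B_{\Gamma\cap D'}(a')\to B_\Gamma(a)\to B_{\Gamma\cap D''}(a)\to0.$$
The length of $\Gamma\cap D''$ is bounded independently of $k$, so $H^0(B(a))$ surjects onto the sections of the last term. Since $\eta$ kills $H^0(B(a))$, it is nonzero on the first term. Lemma 2.4 applied to $D'$ now shows that $Y$ is a carrier of $(B,V)$. ∎
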